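\documentclass[11pt]{article}

\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\DV}{\mathsf V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jt}{\langle\theta\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{definition*}{Definition}

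\title{\bfseries Almost sure uniqueness in the Calder\'on problem\\ at every H\"older regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In dimension $n\ge3$, we prove that the Dirichlet-to-Neumann map is injective on a class of continuous conductivities defined by a Carleman estimate. This class contains almost every sample of a log-normal Mat\'ern or fractional Brownian conductivity, however small its H\"older exponent. The estimate is obtained by renormalising the characteristic set of the conjugated Laplacian.
\end{abstract}

{\footnotesize\textbf{MSC 2020 --} 35R30; 35R60; 60H25}

\tableofcontents

\section*{Introduction}

Let $\Omega\subset\IR^n$ be a bounded open set and $\gamma$ a function bounded between two positive constants. For $f\in H^1(\Omega)$, let $u_f\in f+H_0^1(\Omega)$ be the solution of
$$
L_\gamma u_f:=-\dv(\gamma\nabla u_f)=0.
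$$
The Dirichlet-to-Neumann map is the bilinear form
$$
\langle\Lambda_\gamma f,f'\rangle:=\int_\Omega\gamma\nabla u_f\cdot\nabla f',
$$
which depends only on the boundary values of $f$ and $f'$. Calder\'on asked in \cite{Calderon} whether it determines the conductivity $\gamma$. In the plane it always does, by a theorem of Astala and P\"aiv\"arinta \cite{AP}.

\medskip

In dimension $n\ge3$, the answer depends on the regularity of $\gamma$. Sylvester and Uhlmann treated smooth conductivities in \cite{SU} using exponentially growing solutions. Brown lowered the regularity to $C^{3/2+\eps}$ in \cite{Brown}, Haberman and Tataru to $C^1$ in \cite{HT}, and Caro and Rogers to Lipschitz in \cite{CR}. Bounded conductivities in $W^{1,n}$ were handled by Haberman \cite{Haberman} for $n=3,4$, then by Chen, Jiang, Liu and Tao \cite{CJLT} in higher dimensions. The lowest H\"older exponent that we know of in the literature is that of the preprint \cite{Holder}, which proves uniqueness in $C^\alpha$ for $n=3$ and $\alpha>(37-2\sqrt{134})/17\approx0.81$. The same work proves unique continuation for $\alpha\ge\frac12$, after Jeznach \cite{Jeznach} had crossed the Lipschitz threshold. In the other direction, the preprint \cite{OA1} constructs two distinct bounded measurable conductivities in dimension three with the same Dirichlet-to-Neumann map.

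\medskip

These results leave out a standard model of heterogeneous media, which is also used as a prior in Bayesian impedance tomography, see Dunlop and Stuart \cite{DS}. It is the log-normal conductivity $\gamma=e^{2Y}$, where $Y$ is the Mat\'ern field
$$
Y=c\,(\kappa^2-\Delta)^{-\frac\nu2-\frac n4}\,\xi .
$$
Here $\xi$ is a white noise on $\IR^n$ and $c,\kappa,\nu>0$. For $\nu<1$, the samples are locally $\alpha$-H\"older only for $\alpha<\nu$. The exponential covariance corresponds to $\nu=\frac12$. The consistency theorem of Abraham and Nickl \cite{AN} concerns much smoother priors. For rough random potentials, Lassas, P\"aiv\"arinta and Saksman \cite{LPS} and Caro, Helin and Lassas \cite{CHL} recover the local strength of the covariance from high frequency scattering data. The question studied here is whether $\Lambda_\gamma$ determines the sample itself. We show that it does, almost surely, for every $\nu>0$ and every $n\ge3$.

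\medskip

The method comes from the study of the Anderson Hamiltonian. Formally,
$$
\gamma^{-\frac12}L_\gamma\gamma^{-\frac12}=-\Delta+\Delta Y+|\nabla Y|^2 .
$$
For $n=3$ and $\nu=\frac12$, the term $\Delta Y$ is a multiple of white noise up to a continuous function, and $|\nabla Y|^2$ is a singular product. Operators of this kind were constructed by Allez and Chouk \cite{AC} and by Gubinelli, Ugurcan and Zachhuber \cite{GUZ}. Building on the frequency cutoff of \cite{GUZ}, Mouzard \cite{Mouzard} parametrises the domain of the Anderson Hamiltonian $H$ on a surface by a map $\Gamma$ made of paraproducts truncated at an adjustable scale. The truncation makes $\Gamma$ close to the identity while $H\Gamma$ is a perturbation of the Laplacian, and the Weyl law passes from one operator to the other. We use this idea to transfer a Carleman estimate. The conjugated Laplacian has a symbol that vanishes on a sphere of codimension two, so we truncate in the distance to that sphere, and we iterate the construction.

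\bigskip

{\noindent\large\textbf{Main results}}

\medskip

Throughout, $n\ge3$ and $\jt:=1+|\theta|$. We call a positive continuous function $\gamma$ on $\IR^n$ \emph{tame} if for every ball $B$ there exist $C,m>0$ such that
\begin{equation}\label{Tame}
\|e^{\theta\cdot x}v\|_{H^1(\IR^n)}\le C\jt^m\,\|e^{\theta\cdot x}L_\gamma v\|_{H^{-1}(\IR^n)}
\end{equation}
for all $\theta\in\IR^n$ and all $v\in H_0^1(B)$, extended by zero. We denote by $\CT$ the set of tame conductivities. The following statement gathers Theorems \ref{Carleman} and \ref{Uniqueness} and Corollary \ref{Matern}.

\begin{theorem*}
\begin{enumerate}
\item[$1)$] Let $\Omega\subset\IR^n$ be any bounded open set and $\gamma_1,\gamma_2\in\CT$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$ in $\Omega$.
\item[$2)$] Let $Y$ be a Mat\'ern field of any index $\nu>0$, a fractional Brownian field of any Hurst index, or a multiscale field in the sense of Section \ref{SecCarleman}. Then almost surely $e^{2(Y+h)}\in\CT$ for all real $h\in C^1(\IR^n)$.
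\end{enumerate}
\end{theorem*}

The set $\CT$ is deterministic. The two conductivities may therefore be sampled from different laws, with any coupling and with unknown trends $h$, and they are not assumed to agree near $\partial\Omega$. As a consequence, the medium is the limit of its best predictions from finitely many measurements. This is Corollary \ref{Reconstruction}.

\begin{corollary*}
Let $\gamma=e^{2Y}$ with $Y$ as above and let $(f_i)$ be dense in $H^1(\Omega)$. Almost surely,
$$
\lim_{k\to\infty}\IE\big[\,Y\ \big|\ \langle\Lambda_\gamma f_i,f_j\rangle,\ i,j\le k\,\big]=Y\quad\text{uniformly on }\overline\Omega.
$$
\end{corollary*}

The theorem settles the almost sure form of Calder\'on's problem for these media. It does not say that every H\"older conductivity is tame, and it does not exclude a competitor outside $\CT$. The proof of $2)$ also requires the small scales of $\log\gamma$ to be stationary.

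\bigskip

{\noindent\large\textbf{Organisation of the paper}}

\medskip

Section \ref{SecOne} proves a lower bound for random perturbations of the conjugated Laplacian. Section \ref{SecTwo} deduces the Carleman estimate, proves uniqueness in $\CT$ and ends with the Gaussian examples. Appendix \ref{AppSymbol} contains the estimates on symbols. Appendix \ref{AppElliptic} states the classical facts we use on elliptic equations and proves two auxiliary lemmas.

\medskip

Besides the truncated parametrisation of \cite{GUZ,Mouzard}, several ingredients are borrowed. A centred random potential is small between projections on thin sets of frequencies. This goes back to Bourgain \cite{Bourgain}, and Black, Drogin and Hern\'andez \cite{BDH} derive such bounds from the noncommutative Khintchine inequality, as we do; see also \cite{CMS}. Absorbing the mean into the symbol at each scale is analogous to the renormalisation of the Fermi surface by Feldman, Salmhofer and Trubowitz \cite{FST}. The deterministic part uses weighted Green operators of Faddeev type, as in \cite{SU}, and the correspondence between solutions with the same Cauchy data, as in \cite{LLS}. Continuation of Green functions into the unknown region is due to Lassas and Uhlmann \cite{LU} in the analytic setting. To our knowledge, a kernel solving a different equation in each variable also appears in the preprint \cite{OA2} on smooth metrics, and we do not claim this object as new. Our contributions are the iteration of Section \ref{SecRenorm} and the proof that a polynomial loss in \eqref{Tame} suffices for uniqueness.

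\section{Local random operators and truncated inverses}\label{SecOne}

After a dilation by $\tau=|\theta|$, the estimate \eqref{Tame} concerns functions supported in a ball of radius of order $\tau$. The Laplacian becomes $-\nabla_\omega^2$, where $\omega=\theta/\tau$ and $\nabla_\omega:=\nabla-\omega$. On such a ball this operator tolerates arbitrary perturbations of size $o(\tau^{-1})$. We show that it tolerates stationary random ones of size $\tau^{-\alpha}$ for any $\alpha>0$. In this section, all objects depend on a large parameter $\tau$ and a unit vector $\omega$, and constants depend on neither. We write $B_R$ for the ball of radius $R$ centred at the origin, and $\|\cdot\|$ for the norm of $L^2(\IR^n)$ and for the associated operator norm.

\subsection{Probabilistic framework}

A \emph{noise} is a probability space with a measure preserving action $(\vartheta_z)$ of $\IR^n$ and with $\sigma$-algebras $\CF(U)$, increasing in $U\subset\IR^n$, such that the $\sigma$-algebras of disjoint sets are independent. White noise and Poisson processes are examples, and a dilation of space turns a noise into a noise. A random field or operator is \emph{stationary} if composing it with $\vartheta_z$ amounts almost surely to translating it by $z$, for each $z$.

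Our random operators $A$ act on compactly supported functions in $L^2$, and $A\one_U$ is bounded for every bounded Borel set $U$. Measurability and expectations refer to the matrix elements $\langle f,Af'\rangle$.

\begin{definition*}
Let $1\le\ell\le\tau$. A stationary random operator $A$ is $\ell$-local if there is a constant $C$ with the following property. For every bounded Borel set $U$, with $C\ell$-neighbourhood $\widetilde U$, the operator $A\one_U$ is $\CF(\widetilde U)$-measurable and equal to $\one_{\widetilde U}A\one_U$. Given $s=s(\tau)>0$, we write $A\prec s$ if
$$
\IE\big[\|A\one_{B_\tau}\|^q\big]^{\frac1q}\le C_{q,\eps}\,\tau^\eps s
$$
for all $q<\infty$ and $\eps>0$.
\end{definition*}

By stationarity, $B_\tau$ may be replaced by $B_{R\tau}$ for any fixed $R$. By Markov's inequality, $A\prec s$ then implies $\|A\one_{B_{R\tau}}\|\le\tau^\eps s$ outside an event of probability $O(\tau^{-k})$, for any $\eps,k>0$. We identify a bounded function of the frequency $\eta$ with the Fourier multiplier that it defines.

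\begin{lemma}\label{Algebra}
Let $A\prec s$ and $A'\prec s'$ be $\ell$-local. Then $A+A'\prec s+s'$ and $AA'\prec ss'$, and both are $\ell$-local. The mean $\IE A$ is an $\ell$-local Fourier multiplier $a$, and for every $\eps>0$,
$$
\|a\|_\infty+\ell^{-1}\|\nabla a\|_\infty\lesssim\tau^\eps s.
$$
\end{lemma}

\begin{proof}
The sum is clear. For the product, write $AA'\one_U=(A\one_{\widetilde U})(A'\one_U)$ and use H\"older's inequality. Next, tile $\IR^n$ by cubes $Q$ of side $\tau$. The functions $(\IE A)\one_Qf$ have supports with bounded overlap, so $\|\IE A\|\lesssim\tau^\eps s$. This operator commutes with translations, hence is a multiplier. Its convolution kernel is supported in a ball of radius $O(\ell)$, and Bernstein's inequality gives the bound on $\nabla a$.
\end{proof}

\subsection{Truncated inverses}

Fix a Schwartz function $\psi\ge0$ of integral one whose Fourier transform is supported in $B_1$, and set
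$$
J:=\psi*(1+|\cdot|^2)^{-\frac12}.
$$
This is a positive elliptic symbol of order $-1$. The multiplier $J$ is thus an isomorphism from $H^{-1}$ to $L^2$ and from $L^2$ to $H^1$. Its kernel is supported in $B_1$, and the kernel of $J^{-1}$ decays rapidly away from the origin. The operator $J(-\nabla_\omega^2)J$ is the $1$-local multiplier
$$
p_\omega(\eta):=J(\eta)^2\big(|\eta|^2-1+2i\,\omega\cdot\eta\big).
$$
It is bounded with bounded gradient, and it vanishes on the sphere $\Sigma=\{|\eta|=1,\ \omega\cdot\eta=0\}$. We call a complex symbol $p$ \emph{admissible} if $\|p-p_\omega\|_{C^1(\IR^n)}\le c_0$, for a small constant $c_0$ fixed in Appendix \ref{AppSymbol}. The next lemma, proved there, inverts $p$ down to distance $1/\ell'$ from its zeros.

\begin{lemma}\label{Inverse}
Let $p$ be admissible and $\ell'\ge1$. There exists a multiplier $g$ with kernel supported in $B_{\ell'}$ such that $g$ and $\chi:=1-pg$ satisfy
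$$
\|g\|_\infty\lesssim\ell',\qquad\|\chi\|_\infty\lesssim1,\qquad\sup_{|\eta|\ge2}|\chi(\eta)|\lesssim\frac1{\ell'}.
$$
Moreover, for any ball $U$ of radius $\ell\in[1,\ell']$,
\begin{equation}\label{Thin}
\|\chi\one_U\|\lesssim\frac\ell{\ell'}\Big(\log\frac{2\ell'}\ell\Big)^{\frac12}.
\end{equation}
\end{lemma}

Take $\ell'/\ell$ equal to a large constant and write $f=gpf+\chi f$. We get
\begin{equation}\label{Poincare}
\|f\|\lesssim\ell\,\|pf\|
\end{equation}
for every admissible $p$ and every $f$ supported in a ball of radius $\ell\ge1$.

\subsection{Concentration}

The truncation leaves the error $\chi$, which is not small. A centred local operator nevertheless becomes smaller when it is placed between two copies of $\chi$. To prove this, we use the noncommutative Khintchine inequality of Lust-Piquard \cite{LP} together with symmetrisation. For finitely many independent centred random Hilbert--Schmidt operators $X_i$ and $2\le q<\infty$, they give
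\begin{equation}\label{Khintchine}
\IE\tr\Big|\sum_iX_i\Big|^q\le C_q\,\IE\Big[\tr\Big(\sum_iX_i^*X_i\Big)^{\frac q2}+\tr\Big(\sum_iX_iX_i^*\Big)^{\frac q2}\Big].
\end{equation}

\begin{proposition}\label{Concentration}
Let $1\le\ell\le\ell'\le\tau$, let $p$ be admissible and $\ell$-local, and let $\chi$ be given by Lemma \ref{Inverse}. If $W\prec s$ is $\ell$-local and $\IE W=0$, then
$$
\chi W\chi\prec\frac\ell{\ell'}\,s.
$$
\end{proposition}

\begin{proof}
Since $\chi$ is $\ell'$-local, we have $\chi W\chi\one_{B_\tau}=\chi W\one_U\chi\one_{B_\tau}$ for a set $U\subset B_{C\tau}$ which is a union of cubes $Q$ from a grid of side $\ell$. Put $M:=\|W\one_U\|$ and $\chi_0:=\chi\one_{|\eta|\le2}$. Replacing $\chi$ by $\chi_0$ changes $\chi W\one_U\chi$ by $O(M/\ell')$ in norm. It remains to bound the sum of the operators
$$
X_Q:=\chi_0W\one_Q\chi_0=\chi_0\one_{\widetilde Q}W\one_Q\chi_0 .
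$$
They are centred and Hilbert--Schmidt. Split the cubes into a bounded number of classes, in each of which the sets $\widetilde Q$ are disjoint. Within one class, the $X_Q$ are independent. By \eqref{Thin}, the norms $\|\chi_0\one_{\widetilde Q}\|$ and $\|\one_Q\chi_0\|$ are at most $\beta:=C\frac\ell{\ell'}(\log2\tau)^{1/2}$. Hence
$$
X_Q^*X_Q\le\beta^2M^2\,\chi_0^*\one_Q\chi_0\quad\text{and}\quad X_QX_Q^*\le\beta^2M^2\,\chi_0\one_{\widetilde Q}\chi_0^* .
$$
The symbol $\chi_0$ is bounded and supported in a fixed ball. After summation over the class, both sides therefore have norm $O(\beta^2M^2)$ and trace $O(\beta^2M^2\tau^n)$. Now \eqref{Khintchine} gives
$$
\IE\Big\|\sum_QX_Q\Big\|^q\lesssim\tau^n\beta^q\,\IE M^q .
$$
Since $q$ can be taken arbitrarily large, this is the claim.
\end{proof}

\subsection{Renormalisation}\label{SecRenorm}

We consider a perturbation $V_\tau$ that is well approximated by operators of shorter range. More precisely, fix $\alpha>0$ and assume that we are given $\ell$-local operators $V_\ell$ such that, uniformly in $1\le\ell\le\tau$,
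\begin{equation}\label{Hyp}
V_1\prec\tau^{-\alpha}\quad\text{and}\quad V_\tau-V_\ell\prec\frac{\tau^{-\alpha}}\ell .
\end{equation}
Fix an integer $N\ge3/\alpha$ and set
$$
\delta:=\tau^{-\frac1N}\quad\text{and}\quad\ell_j:=\delta^{-j}\quad(0\le j\le N).
$$
Then $\tau^{-\alpha}\le\delta^3$ and $\ell_N=\tau$. Each step below gains a factor $\delta$ in the size of the perturbation and loses a factor $\delta^{-1}$ in its range. The number of steps does not depend on $\tau$.

\begin{proposition}\label{Iteration}
For large $\tau$ and $0\le j\le N$, there exist $\ell_j$-local operators $\Phi_j,\Gamma_j,W_j$ and a deterministic $\ell_j$-local multiplier $p_j$ such that
$$
\Phi_j\,(p_\omega+V_{\ell_j})\,\Gamma_j=p_j+W_j .
$$
They satisfy $\IE W_j=0$ and
$$
\Phi_j-1\prec\delta,\qquad\Gamma_j-1\prec\delta,\qquad W_j\prec\frac{\delta^2}{\ell_j},\qquad\|p_j-p_\omega\|_{C^1}\lesssim\delta .
$$
\end{proposition}

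\begin{proof}
For $j=0$, take $\Phi_0=\Gamma_0=1$, $p_0=p_\omega+\IE V_1$ and $W_0=V_1-\IE V_1$, and apply Lemma \ref{Algebra}.

Assume the statement for some $j<N$, and write $p=p_j$, $W=W_j$, $\ell=\ell_j$ and $\ell'=\ell_{j+1}=\ell/\delta$. For large $\tau$ the symbol $p$ is admissible. Let $g$ and $\chi$ be given by Lemma \ref{Inverse} at scale $\ell'$. Both are $\ell'$-local, and $Wg\prec\delta$ and $gW\prec\delta$. Since $gp=pg=1-\chi$, we have
$$
(1-Wg)(p+W)=p+W\chi-WgW,
$$
and then
$$
(1-Wg)(p+W)(1-gW\chi)=p+\chi W\chi-W\chi gW\chi-WgW(1-gW\chi).
$$
Define $\Phi_{j+1}:=(1-Wg)\Phi_j$ and $\Gamma_{j+1}:=\Gamma_j(1-gW\chi)$. These operators satisfy the required bounds, and
$$
\Phi_{j+1}(p_\omega+V_{\ell'})\Gamma_{j+1}=p+Z
$$
with the $\ell'$-local operator
$$
Z:=\chi W\chi-W\chi gW\chi-WgW(1-gW\chi)+\Phi_{j+1}(V_{\ell'}-V_\ell)\Gamma_{j+1}.
$$
Each of the four terms is $\prec\delta^3/\ell=\delta^2/\ell'$. This follows from Proposition \ref{Concentration} for the first, from Lemma \ref{Algebra} for the second and the third, and from \eqref{Hyp} for the last. Set
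$$
p_{j+1}:=p+\IE Z\quad\text{and}\quad W_{j+1}:=Z-\IE Z.
$$
Lemma \ref{Algebra} gives $W_{j+1}\prec\delta^2/\ell'$ and $\|\IE Z\|_{C^1}\lesssim\tau^\eps\delta^2\le\delta$ for $\eps\le1/N$.
\end{proof}

The counterterm $p_N-p_\omega$ may be much larger than $\tau^{-1}$, so it cannot be discarded. We never need its value, because \eqref{Poincare} holds for all admissible symbols.

\begin{theorem}\label{LowerBound}
Assume \eqref{Hyp} and let $R\ge1$. There is a constant $C$ such that, outside an event of probability $O(\tau^{-k})$ for every $k$,
$$
\|f\|\le C\tau\,\|(p_\omega+V_\tau)f\|
$$
for all $f\in L^2$ supported in $B_{R\tau}$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{Iteration} with $j=N$ and drop this index. The operator $\Gamma':=\sum_{i=0}^N(1-\Gamma)^i$ is $\tau$-local. It satisfies $\Gamma'-1\prec\delta$ and
$$
1-\Gamma\Gamma'=(1-\Gamma)^{N+1}\prec\frac\delta\tau .
$$
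It follows that $\Phi(p_\omega+V_\tau)=p\Gamma'+E$, where
$$
E:=W\Gamma'+\Phi(p_\omega+V_\tau)(1-\Gamma\Gamma')\prec\frac\delta\tau .
$$
By locality, $f$, $\Gamma'f$ and $(p_\omega+V_\tau)f$ are supported in $B_{R'\tau}$ for a fixed $R'$. Outside an event of the stated probability, the restrictions of $\Phi-1$ and $\Gamma'-1$ to $L^2(B_{R'\tau})$ have norm at most $\frac12$, and that of $E$ has norm at most $\delta^{1/2}/\tau$. Applying \eqref{Poincare} to $\Gamma'f$, we obtain
$$
\|f\|\le2\|\Gamma'f\|\lesssim\tau\|p\Gamma'f\|\lesssim\tau\|(p_\omega+V_\tau)f\|+\delta^{\frac12}\|f\| .
$$
The last term is absorbed for large $\tau$.
\end{proof}

\section{The Calder\'on problem}\label{SecTwo}

The classical proof of uniqueness recovers the Fourier transform of the potential $\Delta Y+|\nabla Y|^2$ from the behaviour of exponentially growing solutions. For the fields considered here this potential is not defined, and we proceed in two independent steps.
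\begin{enumerate}
\item[$1)$] We apply the Liouville transform only to the scales of $Y$ larger than $1/|\theta|$. The result is a perturbation of the Laplacian that satisfies \eqref{Hyp}. This gives \eqref{Tame} in Section \ref{SecCarleman}.
\item[$2)$] If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, each solution $u$ for $\gamma_1$ has a partner $Tu$ for $\gamma_2$ with the same Cauchy data. In Section \ref{SecGreen}, we use \eqref{Tame} to apply $T$ to a Green function, and the result has a pole of finite order. In Section \ref{SecUnique}, Green's identity forces this pole to be no worse than $|x-y|^{2-n}$, which implies that $T$ is the identity.
\end{enumerate}

\subsection{Carleman estimate}\label{SecCarleman}

\begin{definition*}
A multiscale field of order $\alpha\in(0,1)$ is a sum $Y=\sum_{i\ge1}Y_i$ of real stationary fields with $C^2$ samples, defined on the same noise, such that $Y_i(x)$ is $\CF(B(x,2^{-i}))$-measurable and
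$$
\IE\big[\|\nabla^kY_i\|_{L^\infty(B_1)}^q\big]^{\frac1q}\le C_q\,2^{i(k-\alpha)}
$$
for all $i\ge1$, $k\in\{0,1,2\}$ and $q<\infty$.
\end{definition*}

The $Y_i$ need not be Gaussian, isotropic or independent of each other. By the Borel--Cantelli lemma, almost surely and for every $R$,
\begin{equation}\label{Pathwise}
\|\nabla^kY_i\|_{L^\infty(B_R)}=O\big(2^{i(k-\frac\alpha2)}\big)\quad\text{for }k\in\{0,1,2\}.
\end{equation}
In particular, $Y$ is continuous.

\medskip

We first write down the truncated Liouville transform. Let $\gamma=e^{2U}$ with $U$ continuous and let $S$ be a real $C^2$ function. For compactly supported $w,w'\in H^1$,
$$
\int\gamma\,\nabla(e^{-S}w)\cdot\nabla(e^{-S}w')=\int e^{2(U-S)}(\nabla w-w\nabla S)\cdot(\nabla w'-w'\nabla S).
$$
Let $\theta=\tau\omega$ with $|\omega|=1$, and write $f^\tau(x):=f(x/\tau)$. Expanding the product, conjugating by $e^{\theta\cdot x}$ and dilating, we get for compactly supported $v\in H^1$
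\begin{equation}\label{Liouville}
\big(-\nabla_\omega^2+\DV(a,b)\big)\big(e^{\theta\cdot x+S}v\big)^\tau=\tau^{-2}\big(e^{\theta\cdot x-S}L_\gamma v\big)^\tau .
\end{equation}
Here $a:=(e^{2(U-S)}-1)^\tau$, $b:=\nabla(S^\tau)$ and
$$
\DV(a,b)w:=-\nabla_\omega\cdot(a\nabla_\omega w)+\dv(abw)-ab\cdot\nabla w+\big(\dv b+(1+a)|b|^2\big)w .
$$
Suppose that $a'$ is bounded by a fixed constant. Then the norm of $\DV(a,b)-\DV(a',b')$ from $H_0^1$ of a ball to $H^{-1}(\IR^n)$ is at most a constant times
\begin{equation}\label{Lipschitz}
\|a-a'\|_\infty(1+\|b\|_\infty)^2+\|\dv(b-b')\|_\infty+\big(\|a'\|_\infty+\|b\|_\infty+\|b'\|_\infty\big)\|b-b'\|_\infty,
\end{equation}
where the norms are taken on that ball.

\begin{theorem}\label{Carleman}
Let $Y$ be a multiscale field of any order $\alpha\in(0,1)$. Almost surely, for every real $h\in C^1(\IR^n)$, the conductivity $\gamma=e^{2(Y+h)}$ is tame, and one can take $m=1$ in \eqref{Tame}.
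\end{theorem}

\begin{proof}
\emph{The random perturbation.} Let $\varphi$ be a bounded Lipschitz function with $\varphi(t)=e^{2t}-1$ for $|t|\le1$. For $1\le\ell\le\tau$, set
$$
a_*:=\varphi\Big(\sum_{2^i>\tau}Y_i^\tau\Big),\qquad b_\ell:=\sum_{\tau/\ell\le2^i\le\tau}\nabla(Y_i^\tau),\qquad V_\ell:=J\,\DV(a_*,b_\ell)\,J .
$$
The operator $V_\ell$ is $\ell$-local for the dilated noise. Measure functions by the $L^q(\IP)$ norm of their supremum over $B_{2\tau}$. Summing geometric series, we find that $a_*$, $b_\ell$ and $\dv b_\ell$ are $O(\tau^{-\alpha})$, and that
$$
b_\tau-b_\ell=O\big(\tau^{-1}(\tau/\ell)^{1-\alpha}\big)=O(\ell^{-1}),\qquad\dv(b_\tau-b_\ell)=O\big(\tau^{-2}(\tau/\ell)^{2-\alpha}\big)=O(\tau^{-\alpha}\ell^{-1}).
$$
With \eqref{Lipschitz}, this proves \eqref{Hyp}. Put $P:=-\nabla_\omega^2+\DV(a_*,b_\tau)$, so that $JPJ=p_\omega+V_\tau$. By Theorem \ref{LowerBound} and the Borel--Cantelli lemma, the following holds almost surely. For every integer $R$ and all but finitely many $\theta\in\IZ^n$,
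$$
\|f\|\lesssim\tau\|JPJf\|\quad\text{for all }f\in L^2(B_{2R\tau}).
$$
We fix a sample with this property and with \eqref{Pathwise}. The rest of the proof is deterministic.

\smallskip

\emph{Removing $J$.} By \eqref{Pathwise}, the functions $a_*$, $b_\tau$ and $\dv b_\tau$ tend to $0$ uniformly on $B_{3R\tau}$. Hence $P$ is bounded from $H^1_0(B_{3R\tau})$ to $H^{-1}$, uniformly in $\theta$. Let $w\in H_0^1(B_{R\tau})$ and $f:=\one_{B_{2R\tau}}J^{-1}w$. The decay of the kernel of $J^{-1}$ gives $\|Jf-w\|_{H^1}\lesssim\tau^{-2}\|w\|$. Therefore
$$
\|w\|_{H^1}\lesssim\|f\|+\tau^{-2}\|w\|\lesssim\tau\|Pw\|_{H^{-1}}+\tau^{-1}\|w\|,
$$
and for large $\theta\in\IZ^n$,
\begin{equation}\label{ForP}
\|w\|_{H^1}\lesssim\tau\|Pw\|_{H^{-1}} .
\end{equation}

\smallskip

\emph{Adding the trend.} Let $h_\tau$ be the convolution of $h$ with an even mollifier at scale $1/\tau$. Since $h\in C^1$, we have $h-h_\tau=o(\tau^{-1})$, $\nabla h_\tau=O(1)$ and $\Delta h_\tau=o(\tau)$ locally uniformly. Use \eqref{Liouville} with
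$$
U:=Y+h\quad\text{and}\quad S:=h_\tau+\sum_{2^i\le\tau}Y_i .
$$
For large $\tau$, the argument of $\varphi$ in $a_*$ lies in $[-1,1]$ on $B_{R\tau}$. On this ball we thus have
$$
a-a_*=o(\tau^{-1}),\qquad b-b_\tau=O(\tau^{-1}),\qquad\dv(b-b_\tau)=o(\tau^{-1}).
$$
By \eqref{Lipschitz}, the operator $\DV(a,b)-\DV(a_*,b_\tau)$ has norm $o(\tau^{-1})$. So \eqref{ForP} also holds for $-\nabla_\omega^2+\DV(a,b)$. The functions $(e^{\pm S})^\tau$ and their gradients are uniformly bounded on $B_{2R\tau}$, hence these factors can be removed from \eqref{Liouville}. For $v\in H_0^1(B_R)$, this yields
$$
\|(e^{\theta\cdot x}v)^\tau\|_{H^1}\lesssim\tau^{-1}\|(e^{\theta\cdot x}L_\gamma v)^\tau\|_{H^{-1}} .
$$
We have $\|f^\tau\|_{H^1}\ge\tau^{\frac n2-1}\|f\|_{H^1}$ and $\|f^\tau\|_{H^{-1}}\le\tau^{\frac n2+1}\|f\|_{H^{-1}}$, so \eqref{Tame} holds with $m=1$ for large $\theta\in\IZ^n$. It holds for $\theta=0$ by coercivity. A bounded change of $\theta$ changes both sides by bounded factors, which gives the estimate for every $\theta$.
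\end{proof}

\subsection{The mixed Green function}\label{SecGreen}

In this section and the next, $\gamma_1,\gamma_2\in\CT$ satisfy $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, and all functions are real. The letter $m$ denotes an exponent which may increase from line to line. Fix an open ball $B$ containing $\overline\Omega$. Put $\CH:=H^1(B)$ and $\CH_0:=H_0^1(B)$, and define $L_1:\CH\to\CH'$ by $\langle L_1u,u'\rangle=\int_B\gamma_1\nabla u\cdot\nabla u'$. We use the weighted norms
$$
\|u\|_\theta:=\|e^{\theta\cdot x}u\|_\CH\quad\text{and}\quad\|f\|_\theta':=\|e^{\theta\cdot x}f\|_{\CH'} .
$$
A $\sigma$-\emph{solution} is a weak solution of $L_\sigma u=0$, always taken continuous. Let $\CS\subset\CH$ be the space of $\gamma_1$-solutions in $B$.

\medskip

For $u\in\CS$, let $Tu:=u+v$, where $v\in H_0^1(\Omega)$ is chosen so that $Tu$ is a $\gamma_2$-solution in $\Omega$. In particular $T1=1$. Let $\widetilde\gamma$ be equal to $\gamma_2$ in $\Omega$ and to $\gamma_1$ elsewhere.

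\begin{lemma}\label{Transfer}
For $u\in\CS$, the function $Tu$ is a $\widetilde\gamma$-solution in $B$, and $\|Tu\|_\theta\lesssim\jt^m\|u\|_\theta$ for all $\theta$.
\end{lemma}

\begin{proof}
The equality of the Dirichlet-to-Neumann maps gives
$$
\int_\Omega\gamma_2\nabla Tu\cdot\nabla\phi=\int_\Omega\gamma_1\nabla u\cdot\nabla\phi\quad\text{for all }\phi\in H^1(\Omega).
$$
This proves the first claim. It also shows that $L_{\gamma_2}v=-\dv\big(\one_\Omega(\gamma_1-\gamma_2)\nabla u\big)$ in $\IR^n$. Hence $\|e^{\theta\cdot x}L_{\gamma_2}v\|_{H^{-1}}\lesssim\jt^2\|u\|_\theta$, and we conclude with \eqref{Tame} for $\gamma_2$.
\end{proof}

The tameness of $\gamma_1$ enters through the next lemma, proved in Appendix \ref{AppElliptic}.

\begin{lemma}\label{Faddeev}
For each $\theta\in\IR^n$ there is a linear map $G_\theta:\CH'\to\CH$ with $\|G_\theta f\|_\theta\lesssim\jt^m\|f\|_\theta'$, such that
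$$
\langle L_1G_\theta f,v\rangle=\langle f,v\rangle\quad\text{and}\quad G_\theta L_1v=v
$$
for all $f\in\CH'$ and $v\in\CH_0$. For $G_0$ one can take the solution operator of the Dirichlet problem in $B$.
\end{lemma}

Let $G(x,y)$ be the kernel of $G_0$. We approximate $G(\cdot,y)$ on half-spaces by elements of $\CS$, to which $T$ can be applied. Let $\rho_0:=\frac12\operatorname{dist}(\Omega,\partial B)$, $y\in\Omega$ and $0<\rho\le\rho_0$. By \eqref{DeGiorgi} and the Riesz theorem, there is $f_{y,\rho}\in L^2(B(y,\rho))$ with $\|f_{y,\rho}\|\lesssim\rho^{-n/2}$ such that
$$
\int f_{y,\rho}\,u=u(y)
$$
for every square integrable $\gamma_1$-solution $u$ in $B(y,\rho)$. In particular, $G_0f_{y,\rho}=G(\cdot,y)$ outside $\overline{B(y,\rho)}$. By Lemma \ref{Faddeev}, both $G_0-G_\theta$ and its transpose take values in $\CS$. Set
$$
u_{\theta,y}:=(G_0-G_\theta)f_{y,\rho}\in\CS .
$$
For any $f\in\CH'$, we have
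\begin{equation}\label{InY}
\langle f,u_{\theta,y}\rangle=\big((G_0-G_\theta)^{\mathsf t}f\big)(y).
\end{equation}
So $u_{\theta,y}$ does not depend on $\rho$, and $y\mapsto\langle f,u_{\theta,y}\rangle$ is a $\gamma_1$-solution. Choosing $\rho=\rho_0/\jt$ and using the two lemmas, we get
\begin{equation}\label{Increment}
\big\|e^{\theta\cdot(x-y)}G_\theta f_{y,\rho}\big\|_\CH+\big\|e^{\theta\cdot(x-y)}T(u_{\theta,y}-u_{\theta',y})\big\|_\CH\lesssim\jt^m
\end{equation}
for $|\theta-\theta'|\le1$, uniformly in $y\in\Omega$. For a unit vector $\omega$ and $r>0$, let
$$
\Pi_{\omega,r}(y):=\{x\in B\,;\ \omega\cdot(x-y)>r\}.
$$

\begin{proposition}\label{Mixed}
For each $y\in\Omega$, there is a $\widetilde\gamma$-solution $F(\cdot,y)$ in $B\setminus\{y\}$ such that, as the integer $k$ goes to infinity,
$$
u_{k\omega,y}\to G(\cdot,y)\quad\text{and}\quad Tu_{k\omega,y}\to F(\cdot,y)\quad\text{in }H^1(\Pi_{\omega,r}(y))
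$$
for all $\omega$ and $r$. It is equal to $G(\cdot,y)$ outside $\overline\Omega$. For $x\in\Omega$, the function $F(x,\cdot)$ is a $\gamma_1$-solution in $\Omega\setminus\{x\}$, and
\begin{equation}\label{Polynomial}
|F(x,y)|\lesssim|x-y|^{-m}\quad\text{for distinct }x,y\in\Omega.
\end{equation}
\end{proposition}

\begin{proof}
On $\Pi_{\omega,r}(y)$, the weight in \eqref{Increment} with $\theta=k\omega$ is at least $e^{kr}$. This gives the first convergence. It also bounds the increments of $Tu_{k\omega,y}$ in $H^1(\Pi_{\omega,r}(y))$ by $C(1+k)^me^{-kr}$. Since $u_{0,y}=0$, this sequence converges to a $\widetilde\gamma$-solution of norm $O(r^{-m-1})$.

The limits for two directions $\omega,\omega'$ agree on $\Pi_{\omega,r}(y)\cap\Pi_{\omega',r}(y)$. Indeed, join $k\omega$ to $k\omega'$ by $2k$ steps of length at most one along the segment. Every $\theta$ on the segment satisfies $|\theta|\le k$, and $\theta\cdot(x-y)\ge kr$ on the intersection. By \eqref{Increment}, the difference $Tu_{k\omega,y}-Tu_{k\omega',y}$ has norm $O(k^{m+1}e^{-kr})$ there. The sets $\Pi_{\omega,r}(y)$ cover $B\setminus\{y\}$, so the limits define $F(\cdot,y)$. It equals $G(\cdot,y)$ outside $\overline\Omega$ because $Tu=u$ there.

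To get \eqref{Polynomial}, take $\omega=\frac{x-y}{|x-y|}$ and $r=\frac12|x-y|$, and apply \eqref{DeGiorgi} on a ball around $x$ of radius comparable to $r$. Finally, fix $x\in\Omega$. The functional $u\mapsto Tu(x)$ is bounded on $\CS$, so $y\mapsto Tu_{k\omega,y}(x)$ is a $\gamma_1$-solution by \eqref{InY}. By \eqref{DeGiorgi} and the bound on the increments, it converges uniformly on $\{y\in\Omega\,;\ \omega\cdot(x-y)>2r\}$. Its limit $F(x,\cdot)$ is thus a $\gamma_1$-solution.
\end{proof}

If $u$ and $u'$ are $\sigma$-solutions in $O\setminus\{y\}$, where $O$ is an open set containing $y$, define
$$
[u,u']_y^\sigma:=\int\sigma\,(u\nabla u'-u'\nabla u)\cdot\nabla\phi,
$$
with $\phi\in C_c^\infty(O)$ equal to $1$ near $y$. The vector field $\sigma(u\nabla u'-u'\nabla u)$ is divergence free in $O\setminus\{y\}$, so the bracket does not depend on $\phi$.

\begin{proposition}\label{Green}
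For $u\in\CS$ and distinct $y,z\in\Omega$, we have
$$
[u,G(\cdot,y)]_y^{\gamma_1}=[Tu,F(\cdot,y)]_y^{\gamma_2}=u(y)\quad\text{and}\quad[F(\cdot,z),F(\cdot,y)]_y^{\gamma_2}=G(y,z).
$$
\end{proposition}

\begin{proof}
For small $\rho$, the function $w:=G_0f_{y,\rho}$ agrees with $G(\cdot,y)$ near the support of $\nabla\phi$. Hence
$$
[u,G(\cdot,y)]_y^{\gamma_1}=\langle L_1w,\phi u\rangle-\langle L_1u,\phi w\rangle=\int f_{y,\rho}\,u=u(y).
$$
Since $\widetilde\gamma=\gamma_2$ near $y$, the second bracket can be computed with $\widetilde\gamma$ and $O=B$. Choose $\phi=1$ near $\overline\Omega$. On the support of $\nabla\phi$ we have $\widetilde\gamma=\gamma_1$, $Tu=u$ and $F=G$, so the two brackets are equal. For the last identity, apply this to $u=u_{k\omega,z}$ with $\omega=\frac{y-z}{|y-z|}$ and a cutoff supported close to $y$, then let $k$ go to infinity.
\end{proof}

\subsection{Order of the pole and uniqueness}\label{SecUnique}

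The last identity of Proposition \ref{Green} is quadratic in $F$, whereas its right-hand side has only the singularity of a Green function. We exploit this through a blow-up and the following lemma, proved in Appendix \ref{AppElliptic}.

\begin{lemma}\label{Rigidity}
Let $K(x,y)$ be continuous for $x\neq y$ in $\IR^n$ and harmonic in $x$, with
$$
|K(x,y)|\lesssim|x-y|^{2-n}\max\big(1,|x-y|^{-m}\big).
$$
If $[K(\cdot,z),K(\cdot,y)]_y^1=0$ for all $y\neq z$, then $K=0$.
\end{lemma}

From now on, $m$ is the exponent in \eqref{Polynomial} and $d(y):=\operatorname{dist}(y,\partial\Omega)$.

\begin{proposition}\label{Order}
The function $\Psi(x,y):=d(y)^m|x-y|^{n-2}|F(x,y)|$ is bounded for distinct $x,y\in\Omega$.
\end{proposition}

\begin{proof}
Suppose that it is not. By \eqref{Polynomial}, we have $\Psi(x,y)\lesssim(d(y)/|x-y|)^m$. So the quantity
$$
\sup_{x\neq y}\ \Psi(x,y)\min\Big(1,\frac{|x-y|}\eps\Big)^m
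$$
is finite for $\eps>0$, and it tends to infinity as $\eps$ goes to $0$. Choose $(x_\eps,y_\eps)$ where at least half of this supremum is reached, and set $r:=|x_\eps-y_\eps|$. Since $\min(1,s)/\min(1,t)\le\max(1,s/t)$, we have
\begin{equation}\label{Peak}
\Psi(x,y)\le2\Psi(x_\eps,y_\eps)\max\Big(1,\frac r{|x-y|}\Big)^m .
\end{equation}
Moreover $\Psi(x_\eps,y_\eps)\to\infty$, which implies
$$
\frac{d(y_\eps)}r\to\infty,\qquad r\to0,\qquad M_\eps:=r^{n-2}|F(x_\eps,y_\eps)|\to\infty .
$$
Consider the rescaled kernels
$$
K_\eps(x,y):=\frac{F(y_\eps+rx,y_\eps+ry)}{F(x_\eps,y_\eps)} .
$$
Their domains exhaust $\{x\neq y\}$, and $d(y_\eps+ry)/d(y_\eps)\to1$ locally uniformly. By \eqref{Peak}, on each compact subset of $\{x\ne y\}$ and for small $\eps$,
$$
|K_\eps(x,y)|\le3|x-y|^{2-n}\max\big(1,|x-y|^{-m}\big).
$$
These kernels solve a uniformly elliptic equation in each variable, so they are equicontinuous by \eqref{DeGiorgi}. Along a subsequence, they converge locally uniformly to a kernel $K$. It is not zero, since $K_\eps(e,0)=1$ for some unit vector $e$ depending on $\eps$. By \eqref{DeGiorgi} again, $\nabla_xK_\eps(\cdot,y)$ converges weakly in $L^2_{\rm loc}(\IR^n\setminus\{y\})$ for each $y$.

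As $\gamma_2$ is continuous, we may also assume that $\sigma_\eps:=\gamma_2(y_\eps+r\,\cdot)$ converges locally uniformly to a positive constant. Thus $K$ is harmonic in $x$ and the brackets pass to the limit. Proposition \ref{Green} and the bound $G(y,z)\lesssim|y-z|^{2-n}$ give
$$
\big|[K_\eps(\cdot,z),K_\eps(\cdot,y)]_y^{\sigma_\eps}\big|=\frac{G(y_\eps+ry,y_\eps+rz)}{r^{n-2}F(x_\eps,y_\eps)^2}\lesssim\frac{|y-z|^{2-n}}{M_\eps^2}\longrightarrow0 .
$$
Lemma \ref{Rigidity} then yields $K=0$, a contradiction.
\end{proof}

\begin{theorem}\label{Uniqueness}
Let $\Omega\subset\IR^n$ be a bounded open set and $\gamma_1,\gamma_2\in\CT$. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$ in $\Omega$.
\end{theorem}

\begin{proof}
Fix $y\in\Omega$. Let $\phi_r$ be a cutoff equal to $1$ on $B(y,r)$ and supported in $B(y,2r)$, with $|\nabla\phi_r|\lesssim1/r$. Since $T1=1$, Proposition \ref{Green} gives for $u\in\CS$
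$$
u(y)-Tu(y)=[Tu-Tu(y),F(\cdot,y)]_y^{\gamma_2}.
$$
Compute the bracket with $\phi_r$. By Proposition \ref{Order}, we have $|F(x,y)|\le C_y\,r^{2-n}$ for $\frac r2\le|x-y|\le4r$. Bounding the two gradients with \eqref{DeGiorgi}, we get
$$
|u(y)-Tu(y)|\le C_y\sup_{B(y,4r)}|Tu-Tu(y)|,
$$
which tends to $0$ with $r$. Hence $T$ is the identity, and $F=G$ by Proposition \ref{Mixed}. Proposition \ref{Green} with $u=1$ now reads
$$
\int\gamma_j\,\nabla G(\cdot,y)\cdot\nabla\phi_r=1\quad\text{for }j=1,2.
$$
By \eqref{DeGiorgi}, the integral $\int|\nabla G(\cdot,y)||\nabla\phi_r|$ stays bounded as $r$ goes to $0$. The continuity of $\gamma_j$ then gives
$$
\lim_{r\to0}\int\nabla G(\cdot,y)\cdot\nabla\phi_r=\frac1{\gamma_j(y)}\quad\text{for }j=1,2,
$$
so that $\gamma_1(y)=\gamma_2(y)$.
\end{proof}

\subsection{Log-normal conductivities}

It remains to check that the Gaussian fields of the introduction fit into our framework. The fractional Brownian field of Hurst index $\nu\in(0,1)$ is
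$$
Y(x)=c\int_{\IR^n}\big(|x-z|^{\nu-\frac n2}-|z|^{\nu-\frac n2}\big)\,\xi(\mathrm dz).
$$
We always take continuous versions of the fields.

\begin{proposition}\label{Gaussian}
Let $\nu\in(0,1)$ and let $\mathsf K$ be a real function, smooth away from the origin and supported in $B_{1/4}$, with $|\nabla^k\mathsf K(x)|\lesssim|x|^{\nu-\frac n2-k}$ for $k\le3$. Then $\mathsf K*\xi$ is a multiscale field of any order $\alpha<\nu$.
\end{proposition}

\begin{proof}
A dyadic partition of unity gives $\mathsf K=\sum_{i\ge1}\mathsf K_i$, with $\mathsf K_i$ smooth and supported in $B_{2^{-i}}$, and $\|\nabla^k\mathsf K_i\|\lesssim2^{i(k-\nu)}$ for $k\le3$. The fields $Y_i:=\mathsf K_i*\xi$ are smooth and stationary, and they have the required measurability. For $q>n$ and $k\le2$, the Sobolev embedding on balls of radius $2^{-i}$ and the equivalence of Gaussian moments give
$$
\IE\|\nabla^kY_i\|_{L^\infty(B_1)}^q\lesssim2^{in}\int_{B_2}\IE\big[|\nabla^kY_i|^q+2^{-iq}|\nabla^{k+1}Y_i|^q\big]\lesssim2^{in}2^{iq(k-\nu)} .
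$$
This is the required bound when $n/q\le\nu-\alpha$, and the lower moments follow.
\end{proof}

\begin{corollary}\label{Matern}
Let $Y$ be a Mat\'ern field or a fractional Brownian field. Almost surely, $e^{2(Y+h)}\in\CT$ for all real $h\in C^1(\IR^n)$.
\end{corollary}

\begin{proof}
The Bessel kernel defining the Mat\'ern field is the sum of a Schwartz function and of a kernel as in Proposition \ref{Gaussian}, with index $\min(\nu,\frac12)$. The kernel $|x|^{\nu-n/2}$ is the sum of such a kernel and of a smooth function whose derivatives of positive order are square integrable. In both cases, $Y$ is a multiscale field plus a field with smooth samples. The exceptional event in Theorem \ref{Carleman} does not depend on $h$, so the smooth part can be included in $h$.
\end{proof}

\begin{corollary}\label{Reconstruction}
Let $Y$ be a multiscale, Mat\'ern or fractional Brownian field and $\gamma=e^{2Y}$. Let $(f_i)$ be dense in $H^1(\Omega)$, and let $\mathcal M_k$ be the $\sigma$-algebra generated by $\langle\Lambda_\gamma f_i,f_j\rangle$ for $i,j\le k$. Then almost surely $\IE[Y|\mathcal M_k]$ converges to $Y$ uniformly on $\overline\Omega$.
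\end{corollary}

\begin{proof}
For fixed $B$, $C$ and $m$, the estimate \eqref{Tame} is a closed condition on $\log\gamma\in C(\IR^n)$. So $\{U\,;\ e^{2U}\in\CT\}$ is a Borel set of full measure for the law of $Y$. It contains a countable union of compact sets which still has full measure. Restrict the functions of this union to $\overline\Omega$. On the resulting $\sigma$-compact subset of $C(\overline\Omega)$, the map $U\mapsto(\langle\Lambda_{e^{2U}}f_i,f_j\rangle)_{i,j}$ is continuous, and it is injective by Theorem \ref{Uniqueness}. Its inverse is therefore Borel. Thus $Y|_{\overline\Omega}$ is almost surely equal to a function measurable for $\bigvee_k\mathcal M_k$. It is integrable in the separable Banach space $C(\overline\Omega)$, and the martingale convergence theorem applies.
\end{proof}

\appendix

\section{Symbol estimates}\label{AppSymbol}

We first fix the constant $c_0$ in the definition of admissible symbols.

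\begin{lemma}\label{Sublevel}
If $c_0$ is small enough, every admissible $p$ satisfies $|p(\eta)|\ge c_0$ for $|\eta|\ge2$, and
$$
\big|\{|p|\le t\}\cap B(\eta,r)\big|\lesssim t^2r^{n-2}
$$
for all $\eta\in\IR^n$ and $0<t\le r\le1$.
\end{lemma}

\begin{proof}
At $\eta_0\in\Sigma$ we have $\nabla p_\omega=2J^2(\eta_0+i\omega)$. The differential of $p_\omega$ is thus an isomorphism from the plane $E$ spanned by $\eta_0$ and $\omega$ onto $\mathbb C$, uniformly in $\eta_0$ and $\omega$. If $c_0$ is small, then on a small ball around $\eta_0$ of fixed radius,
$$
|p(\eta)-p(\eta')|\gtrsim|\eta-\eta'|\quad\text{whenever }\eta-\eta'\in E.
$$
In this ball, each translate of $E$ meets $\{|p|\le t\}$ in a set of area $O(t^2)$. Cover a fixed neighbourhood of $\Sigma$ by a bounded number of such balls, contained in $B_2$. Outside their union $|p_\omega|$ is bounded from below, so $|p|\ge c_0$ there after decreasing $c_0$. The estimate follows from Fubini's theorem for $t<c_0$, and it is trivial for $t\ge c_0$.
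\end{proof}

\begin{proof}[Proof of Lemma \ref{Inverse}]
Set
$$
\mu:=1+\ell'|p|,\qquad g_0:=\frac{\ell'^2\,\overline p}{1+\ell'^2|p|^2},\qquad g:=g_0*\big(\ell'^n\psi(\ell'\,\cdot)\big).
$$
The kernel of $g$ is supported in $B_{\ell'}$, and $\|g\|_\infty\le\|g_0\|_\infty\le\ell'$. Since $p$ is uniformly Lipschitz, we have $|\nabla g_0|\lesssim\ell'^2\mu^{-2}$ and $\mu(\eta)\lesssim(1+\ell'|\eta-\eta'|)\mu(\eta')$. The mean value theorem gives $|g-g_0|\lesssim\ell'\mu^{-2}$, hence
$$
|\chi|\le|1-pg_0|+|p||g-g_0|\lesssim\mu^{-1}.
$$
This proves the pointwise bounds. Now decompose a ball of radius $1/\ell$ according to the dyadic size of $|p|$ between $1/\ell'$ and $1/\ell$. Lemma \ref{Sublevel} yields
\begin{equation}\label{Average}
\sup_\eta\ \ell^n\int_{B(\eta,1/\ell)}|\chi|^2\lesssim\Big(\frac\ell{\ell'}\Big)^2\log\frac{2\ell'}\ell .
\end{equation}
Let $f$ be supported in a ball of radius $\ell$, which we may centre at the origin. Then $\widehat f=\widehat f*\varrho_\ell$, where $\varrho_\ell=\ell^n\varrho(\ell\,\cdot)$ for a fixed even Schwartz function $\varrho$. The Cauchy--Schwarz inequality gives $|\widehat f|^2\lesssim|\widehat f|^2*|\varrho_\ell|$, so that
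$$
\int|\chi|^2|\widehat f|^2\lesssim\big\||\chi|^2*|\varrho_\ell|\big\|_\infty\int|\widehat f|^2 .
$$
By the rapid decay of $\varrho$, the supremum is controlled by \eqref{Average}. This is \eqref{Thin}.
\end{proof}

\section{Elliptic equations}\label{AppElliptic}

We use two classical results for a measurable $\sigma$ bounded between two positive constants. First, the estimates of Caccioppoli and De Giorgi--Nash--Moser \cite[Chapter 8]{GT} provide $\beta>0$ such that every $\sigma$-solution in $B(x,2r)$ satisfies
\begin{equation}\label{DeGiorgi}
\|u\|_{L^\infty(B(x,r))}+r^\beta[u]_{C^\beta(B(x,r))}+r^{1-\frac n2}\|\nabla u\|_{L^2(B(x,r))}\lesssim r^{-\frac n2}\|u\|_{L^2(B(x,2r))} .
\end{equation}
The exponent and the constant depend only on $n$ and on the bounds of $\sigma$. In particular, locally uniform limits of $\sigma$-solutions are $\sigma$-solutions. Second, the solution operator of the Dirichlet problem in a ball has a symmetric kernel with $0\le G(x,y)\lesssim|x-y|^{2-n}$, which is a $\sigma$-solution in each variable off the diagonal, see \cite{GW}.

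\medskip

The construction of a two-sided inverse from an a priori estimate is also classical, see H\"ormander \cite{Hormander}. We give it to keep track of the dependence on $\theta$.

\begin{proof}[Proof of Lemma \ref{Faddeev}]
The norm of $\CH'$ dominates that of $H^{-1}(\IR^n)$, so \eqref{Tame} gives $\|v\|_\theta\lesssim\jt^m\|L_1v\|_\theta'$ on $\CH_0$. In particular, $L_1\CH_0$ is closed in $\CH'$. Project on it orthogonally for the norm $\|\cdot\|'_\theta$, then invert $L_1$. This defines $A_\theta:\CH'\to\CH_0\subset\CH$ with
$$
A_\theta L_1v=v\ \text{ for }v\in\CH_0\quad\text{and}\quad\|A_\theta f\|_\theta\lesssim\jt^m\|f\|_\theta' .
$$
Since $\|\cdot\|_\theta'$ is dual to $\|\cdot\|_{-\theta}$, the transpose $A_{-\theta}^{\mathsf t}:\CH'\to\CH$ satisfies the same bound. By the symmetry of $L_1$, it also satisfies $\langle L_1A_{-\theta}^{\mathsf t}f,v\rangle=\langle f,v\rangle$ for $v\in\CH_0$. The operator
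$$
G_\theta:=A_\theta+A_{-\theta}^{\mathsf t}(1-L_1A_\theta)
$$
then verifies both identities. Its norm is polynomial in $\theta$, because $\|L_1u\|_\theta'\lesssim\jt^2\|u\|_\theta$. The Dirichlet solution operator is bounded and verifies the two identities as well, so it may be used for $\theta=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Rigidity}]
Let $\CN=c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$. If $P$ is a homogeneous harmonic polynomial of degree $k$, then $P(\partial)\CN$ is a nonzero multiple of $P(x)|x|^{2-n-2k}$. Expanding $K(\cdot,y)$ in spherical harmonics around $y$ and using the bound on $K$, we thus get
$$
K(x,y)=\big(P_y(\partial)\CN\big)(x-y)
$$
for a harmonic polynomial $P_y$ of degree at most $m$. Its coefficients are integrals of $K(\cdot,y)$ over the unit sphere around $y$, hence are continuous in $y$.

For $u$ harmonic near $y$, we have $[u,\CN(\cdot-y)]_y^1=u(y)$. Differentiation in $y$ gives
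$$
[u,(P(\partial)\CN)(\cdot-y)]_y^1=\big(P(-\partial)u\big)(y)
$$
for any polynomial $P$. The hypothesis therefore reads
$$
\big(P_y(-\partial)P_z(\partial)\CN\big)(y-z)=0\quad\text{for all }y\neq z.
$$
Suppose that $K\neq0$. Choose $y$ such that the degree $k$ of $P_y$ is maximal, and let $Q\neq0$ be the homogeneous part of $P_y$ of degree $k$. Put $z=y-sx$ with $x\ne0$, multiply by $s^{n-2+2k}$ and let $s$ decrease to $0$. We obtain $Q(\partial)^2\CN=0$ away from the origin. The Fourier transform of this distribution, a multiple of $Q(\eta)^2/|\eta|^2$, is then a polynomial. Since $|\eta|^2$ is irreducible, it divides $Q$. A harmonic polynomial divisible by $|\eta|^2$ is zero, a contradiction.
\end{proof}

\end{document}
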